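\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amsthm, amssymb, times, enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\real}{{\mathbb R}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\reg}{\mathrm{reg}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmintro}{Theorem}
\newtheorem{questionintro}[thmintro]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

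\begin{document}

\title{{\bf Real points of motivic spheres\\ and set-theoretic complete intersections}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that over $\Q$, over $\real$, and over every other formally real field, there are smooth geometrically connected curves in $\PP^3$ that are not set-theoretic complete intersections. A twisted form of Macaulay's rational quartic is one of them. Over the same fields we give a negative answer to Murthy's question whether local complete intersections in affine space are set-theoretic complete intersections; the counterexample is a smooth rational surface in $\A^4$. The obstruction comes from comparing the real and complex points of the motivic sphere $\A^r \setminus 0$. We show that it is the only obstruction for a large class of real affine surfaces, and we use clutching functions to produce examples in every even codimension.
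\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

\section{Introduction}
The subject of this paper is the number of equations needed to define a smooth variety. Let $k$ be a field, and let $Z$ be a closed subvariety of codimension $r$ in $\A^n_k$ or $\PP^n_k$. One says that $Z$ is a {\em set-theoretic complete intersection over $k$} if its ideal is the radical of an ideal generated by $r$ polynomials with coefficients in $k$, homogeneous in the projective case. Thus the equations must have the correct zeros over an algebraic closure of $k$, and not just over $k$. Two classical questions ask whether smoothness is enough for such equations to exist; see \cite{Lyu} for a survey.

\begin{questionintro}
\label{q:curves}
Is every smooth geometrically connected curve in $\PP^3_k$ a set-theoretic complete intersection?
\end{questionintro}

\begin{questionintro}[Murthy]
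\label{q:murthy}
Is every local complete intersection in $\A^n_k$, in particular every smooth subvariety, a set-theoretic complete intersection?
\end{questionintro}

Question \ref{q:curves} has its origin in the work of Kronecker. Kneser showed that three surfaces suffice over an algebraically closed field \cite{Kneser}, and Hartshorne showed that geometric connectedness is necessary \cite{Har62}. The standard test case is Macaulay's quartic $[s^4:s^3t:st^3:t^4]$. It is a set-theoretic complete intersection in every positive characteristic \cite{Har79}; for partial results in characteristic zero, see \cite{Jaffe,HP}. The answer to Question \ref{q:murthy} is positive, over any field, for curves \cite{Ferrand,Szpiro,MK} and for subvarieties with trivial conormal bundle \cite{Bor}. It is also positive for various classes of surfaces \cite{Mur78,BMS}. (This question is different from Murthy's conjecture on generators of the ideal itself, for which see \cite{Das}.) We know of no earlier counterexample to either question over any field. The usual lower bounds for the number of equations come from the coherent, singular or \'etale cohomology of the complement of $Z$, as in \cite{Har62,Newstead,BS}, and they see only the geometry over an algebraic closure.

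Our starting point is the paper \cite{ADF} of Asok, Doran and Fasel, which identifies the split affine quadrics with motivic spheres and names complete intersection problems as an intended application. A system of $r$ equations for $Z \subset \A^n$ is, in particular, a morphism
\[
\A^n \setminus Z \longrightarrow \A^r \setminus 0 \sim_{\A^1} S^{r-1}_s \wedge {\mathbf G}_{\mathrm m}^{\wedge r}.
\]
The complex points of this sphere have the homotopy type of $S^{2r-1}$, and the morphism pulls back the fundamental class to a positive multiple of the linking class of $Z(\cplx)$. Its real points have the homotopy type of $S^{r-1}$, on which the fundamental class of $S^{2r-1}$ vanishes. So, if the equations are real, no real $(2r-1)$-cycle can link $Z(\cplx)$. The conclusion does not depend on the degrees of the equations or on the multiplicity with which they define $Z$, and it fails in very simple examples. Our first result answers Question \ref{q:curves} negatively over formally real fields.

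\begin{thmintro}[See Theorem \ref{thm:curves} and Example \ref{ex:macaulay}]
\label{thmintro:curves}
Let $C \subset \PP^3_{\real}$ be a smooth geometrically connected curve of degree $d$ and genus $g$ with no real points. If
\[
d \equiv 2g \pmod 4,
\]
then $C$ is not a set-theoretic complete intersection over $\real$. The image of the conic $x^2+y^2+z^2=0$ under
\[
[x:y:z] \longmapsto [x^2-y^2:2xy:xz:yz]
\]
is a smooth quartic in $\PP^3_{\Q}$ that is not a set-theoretic complete intersection over any formally real field. Over $\Q(i)$ it is projectively equivalent to Macaulay's quartic.
\end{thmintro}

In fact, the cones over these curves cannot be defined by two real formal power series. Moreover, every smooth projective real curve without real points has embeddings in $\PP^3$ to which the theorem applies (Corollary \ref{cor:everycurve}).

The quartic above is the curve at infinity of a familiar embedding of the projective plane in four-space, which appears in the book of Hilbert and Cohn-Vossen \cite{HCV}. This surface answers Question \ref{q:murthy} negatively, in the smallest possible dimension and codimension. It also shows that the phenomenon is not confined to varieties without rational points.

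\begin{thmintro}[See Theorem \ref{thm:veronese}]
\label{thmintro:surface}
The formula
\[
[x:y:z] \longmapsto \frac{(x^2-y^2,\ 2xy,\ xz,\ yz)}{x^2+y^2+z^2}
\]
identifies the complement of the conic $x^2+y^2+z^2=0$ in $\PP^2_{\Q}$ with a smooth closed surface in $\A^4_{\Q}$. This surface is not a set-theoretic complete intersection over any formally real field. It is one over $\cplx$.
\end{thmintro}

For a smooth subvariety, the obstruction is the twisted Euler class of the normal bundle of the real locus. Under the hypothesis that Murthy used over algebraically closed fields \cite{Mur78}, there is no other obstruction for surfaces in $\A^4_{\real}$.

\begin{thmintro}[See Theorem \ref{thm:criterion}]
\label{thmintro:criterion}
Let $Z \subset \A^4_{\real}$ be a smooth geometrically connected surface such that $c_1(\omega_Z)^2$ vanishes in $CH^2(Z_{\cplx})$; for example, $Z$ may be geometrically rational. Then $Z$ is a set-theoretic complete intersection over $\real$ if and only if every compact component of $Z(\real) \subset \real^4$ has normal Euler number zero.
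\end{thmintro}

In \cite{ADF}, Suslin's matrices serve as clutching functions for vector bundles on even-dimensional quadrics. Their real counterparts are the Clifford matrices of \cite{ABS}. Perturbing these gives counterexamples in higher codimension.

\begin{thmintro}[See Theorem \ref{thm:determinantal}]
\label{thmintro:determinantal}
Let $r \geq 2$ be even. There exist
\begin{enumerate}[noitemsep,topsep=1pt]
\item a smooth subvariety of codimension $r$ in $\A^n_{\Q}$, for every $n \geq 2r$, and
\item a smooth arithmetically Cohen--Macaulay subvariety of codimension $r$ in $\PP^{2r-1}_{\Q}$,
\end{enumerate}
all geometrically connected, none of which is a set-theoretic complete intersection over any formally real field.
\end{thmintro}

\begin{remintro}
Question \ref{q:curves} is most often asked for algebraically closed $k$. We do not settle either question in that case, and the last sentence of Theorem \ref{thmintro:surface} shows that our obstruction can disappear over $\cplx$. What the theorems do show is that a positive answer over $\cplx$ cannot come from a construction that works over the field of definition, as the constructions for affine curves do.
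\end{remintro}

The topological invariants that we use are not new. For surfaces in $\real^4$ the invariant is Whitney's normal Euler number \cite{Whitney,Massey}. For projective varieties without real points it is, up to normalization, Ekholm's shade number \cite{Ekholm}, which for space curves is a case of Viro's encomplexed writhe \cite{Viro}. The count of solitary double points in Proposition \ref{prop:congruence} follows Viro's description. Our contribution is the observation that these invariants vanish for set-theoretic complete intersections, together with its consequences.

\subsubsection*{Note on prerequisites}
Although the idea comes from motivic spheres, no $\A^1$-homotopy theory is used in the proofs. Theorem \ref{thmintro:curves} rests on the Brouwer degree and on the theory of generic projections of curves. The counterexample of Theorem \ref{thmintro:surface} uses Thom classes and a congruence of Whitney. The positive statements in Theorems \ref{thmintro:surface} and \ref{thmintro:criterion} use splitting theorems for vector bundles on affine surfaces, which we recall. Theorem \ref{thmintro:determinantal} uses the results of \cite{ABS}.

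\subsubsection*{Preliminaries/Notation}
A field is {\em formally real} if $-1$ is not a sum of squares in it, or equivalently if it embeds in a real closed field. Real and complex points carry the Euclidean topology. Complex manifolds and $\real^n$ have their standard orientations, and singular cohomology has integer coefficients unless we say otherwise. We write $\im: \cplx^n \to \real^n$ for the coordinatewise imaginary part, $Z_{\reg}$ for the smooth locus of $Z$, and $\widehat Y \subset \cplx^{n+1}$ for the affine cone over $Y \subset \PP^n(\cplx)$.

A real vector bundle $\nu$ of rank $r$ on a space $M$ has an orientation local system $\Z(\nu)$, a Thom class $u_\nu$ with coefficients in $\Z(\nu)$, and an Euler class $e(\nu) \in H^r(M,\Z(\nu))$. If $M \subset \real^4$ is a closed connected surface with normal bundle $\nu$, then $\Z(\nu)$ is the orientation system of $M$, so $H^2(M,\Z(\nu)) \cong \Z$. The integer corresponding to $e(\nu)$ is the {\em normal Euler number} of $M$.

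\section{An obstruction from real points}
\label{s:obstruction}
This section establishes two forms of the obstruction. Subsection \ref{ss:smooth} treats smooth subvarieties. Subsection \ref{ss:lambda} treats possibly singular subvarieties of half the ambient dimension, and can be applied to cones. Subsection \ref{ss:fields} passes from $\real$ to other fields.

\subsection{The Euler class of the real normal bundle}
\label{ss:smooth}
Let $\Omega$ be a complex manifold and $Z \subset \Omega$ a closed analytic subset of pure codimension $r \geq 1$. Suppose $f: \Omega \to \cplx^r$ is holomorphic and $f^{-1}(0) = Z$. For $z \in Z_{\reg}$, choose a germ of $r$-dimensional complex submanifold transverse to $Z$ at $z$. The restriction of $f$ to this germ has an isolated zero at $z$. Write $m(z)$ for its local degree.

\begin{lem}
\label{lem:multiplicity}
The integer $m(z)$ is positive and independent of the chosen germ, and the function $m$ is locally constant on $Z_{\reg}$.
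\end{lem}

\begin{proof}
A holomorphic map germ $(\cplx^r,0) \to (\cplx^r,0)$ with an isolated zero has positive local degree \cite[Appendix B]{Milnor}. Two small transverse discs, centered at the same point or at nearby points of $Z_{\reg}$, can be joined by a continuous family of transverse discs each meeting $Z$ only at its center. The map $f$ has no zero on the boundary spheres, so the degree is constant in the family.
\end{proof}

\begin{thm}
\label{thm:euler}
Let $X$ be a smooth variety over $\real$ and $Z \subset X$ a smooth closed subvariety of pure codimension $r \geq 1$. Let $\nu$ be the normal bundle of $Z(\real)$ in $X(\real)$. If $Z$ is set-theoretically the zero locus of a morphism $f: X \to \A^r_{\real}$, then $e(\nu) \in H^r(Z(\real),\Z(\nu))$ is a torsion class.
\end{thm}

\begin{proof}
Let $u \in H^{2r}(X(\cplx),X(\cplx) \setminus Z(\cplx))$ be the Thom class of $Z(\cplx)$, and let $u_0$ be the positive generator of $H^{2r}(\cplx^r,\cplx^r \setminus 0)$. The first group is identified with $H^0(Z(\cplx))$ by restricting to transverse discs. Hence
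\[
f^*u_0 = m \cdot u,
\]
where $m$ is the function of Lemma \ref{lem:multiplicity}. It takes finitely many values, all positive. On real points, $f$ factors through the pair $(\real^r,\real^r \setminus 0)$, whose cohomology vanishes in degree $2r$. Writing $u_{\real}$ for the restriction of $u$ to the pair $(X(\real),X(\real) \setminus Z(\real))$, we obtain $m \cdot u_{\real} = 0$.

To compute $u_{\real}$, choose a tubular neighborhood of $Z(\cplx)$ that is equivariant for complex conjugation. Over $Z(\real)$ the normal bundle of $Z(\cplx)$ is $\nu \oplus i\nu$, and the real points of the neighborhood form the subbundle $\nu$. Up to sign, the Thom class of $\nu \oplus i\nu$ is the product of the Thom classes of the two summands. On the subbundle $\nu$, the second factor restricts to the pullback of $e(\nu)$. Therefore $u_{\real} = \pm u_\nu \smile e(\nu)$, and the Thom isomorphism for $\nu$ gives $m \cdot e(\nu) = 0$.
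\end{proof}

\subsection{The intersection number with the real subspace}
\label{ss:lambda}
Let $Z \subset \cplx^{2r}$ be a closed algebraic subset of pure dimension $r \geq 1$, not necessarily defined over $\real$. Assume that $K := Z \cap \real^{2r}$ is compact. We define an integer $\lambda(Z)$, which is the intersection number of $Z$ with $\real^{2r}$ up to a sign depending only on $r$.

Choose a bounded open neighborhood $W$ of $K$ in $\cplx^{2r}$. The compact set $\im(Z \cap \partial W)$ does not contain $0$, so it misses some open ball $B$ centered at $0$. The map $\im: Z \cap W \to \real^{2r}$ is proper over $B$. The image of the singular points of $Z$ lying in $\overline W$ is compact, and is contained in a semialgebraic set of dimension at most $2r-2$. Its complement $B'$ in $B$ is therefore open, dense and connected. Over $B'$ we have a proper map of oriented manifolds of dimension $2r$, and we let $\lambda(Z)$ be its degree. Explicitly, if $v \in B'$ is a regular value, then
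\begin{equation}
\label{eq:lambda}
\lambda(Z) = \sum_{z \in Z \cap W,\ \im z = v} \varepsilon(z),
\end{equation}
where $\varepsilon(z)$ is the sign of the determinant of $\im: T_zZ \to \real^{2r}$. The result does not depend on $W$, because for small $v$ all the points in the sum lie in any given neighborhood of $K$.

\begin{thm}
\label{thm:vanishing}
With $Z$ and $K$ as above, let $\Omega \subset \cplx^{2r}$ be an open neighborhood of $K$ such that $Z_{\reg} \cap \Omega$ is connected. Suppose there is a holomorphic map $f: \Omega \to \cplx^r$ with
\[
f^{-1}(0) = Z \cap \Omega \qquad \text{and} \qquad f(\Omega \cap \real^{2r}) \subset \real^r.
\]
Then $\lambda(Z) = 0$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:multiplicity}, $f$ has a constant multiplicity $m > 0$ along $Z_{\reg} \cap \Omega$. Choose $W$ with $\overline W \subset \Omega$, and consider
\[
\Phi := (f,\im): \overline W \longrightarrow \cplx^r \times \real^{2r}.
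\]
Source and target have real dimension $4r$. The zero set of $\Phi$ is $K$, which misses $\partial W$. So the Brouwer degree $\deg(\Phi,W,y)$ is defined, and is independent of $y$, for $y$ near $0$. We compute it at two points.

First take $y = (w,0)$ with $w \in \cplx^r \setminus \real^r$ small. A preimage of $y$ would be a real point at which $f$ is not real. There is none, so the degree is $0$.

Next take $y = (0,v)$ with $v$ a small regular value as in \eqref{eq:lambda}. The preimages of $y$ are exactly the points $z$ in that sum. Near such a point choose holomorphic coordinates $(p,q) \in \cplx^r \times \cplx^r$ on a polydisc centered at $z$, with $Z = \{p = 0\}$. Write $\iota(p,q)$ for the map $\im - v$ in these coordinates. After shrinking the polydisc, $\iota(0,q)$ vanishes only at $q = 0$. For $0 \leq t \leq 1$, each of the maps
\[
(p,q) \longmapsto (f(p,q),\, \iota(tp,q)) \qquad \text{and} \qquad (p,q) \longmapsto (f(p,tq),\, \iota(0,q))
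\]
then vanishes only at the origin. These two homotopies join $\Phi - y$ to the product map $(f(p,0),\iota(0,q))$, whose local degree is $m\,\varepsilon(z)$. Summing over $z$, we find that the degree is $m\lambda(Z)$. Hence $\lambda(Z) = 0$.
\end{proof}

Suppose $Y \subset \PP^{2r-1}(\cplx)$ is a closed algebraic subset of pure dimension $r-1$ that is disjoint from $\PP^{2r-1}(\real)$. Then $\widehat Y \cap \real^{2r} = \{0\}$, and we set $\lambda(Y) := \lambda(\widehat Y)$. The map $\im: \widehat Y \to \real^{2r}$ commutes with multiplication by positive real numbers, so it is proper. In \eqref{eq:lambda} we may therefore omit $W$, and $v$ need not be small.

\begin{cor}
\label{cor:obst}
\begin{enumerate}[noitemsep,topsep=1pt]
\item Let $Z \subset \A^{2r}_{\real}$ be geometrically irreducible of dimension $r$, with $Z(\real)$ compact. If $\lambda(Z) \neq 0$, then $Z$ is not a set-theoretic complete intersection over $\real$.
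\item Let $r \geq 2$, and let $Y \subset \PP^{2r-1}_{\real}$ be geometrically irreducible of dimension $r-1$, with no real points. Suppose $\lambda(Y) \neq 0$. Then no $r$ elements of $\real[[x_1,\ldots,x_{2r}]]$ generate an ideal with the same radical as the ideal of $\widehat Y$. In particular, $Y$ is not a set-theoretic complete intersection over $\real$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Theorem \ref{thm:vanishing} with $\Omega = \cplx^{2r}$.

For (2), let $g_1,\ldots,g_s$ be real polynomials generating the ideal of $\widehat Y$. If power series $f_1,\ldots,f_r$ as in the statement exist, then for some $N \geq 1$ the system
\begin{equation}
\label{eq:certificate}
f_i^N = \sum_j a_{ij} g_j, \qquad g_j^N = \sum_i b_{ji} f_i
\end{equation}
has a solution $(f_i,a_{ij},b_{ji})$ in real formal power series. By Artin approximation \cite{Artin}, it has a solution in real convergent power series. On a small ball $\Omega$ about the origin, the new $f_i$ define $\widehat Y \cap \Omega$ and take real values at real points. The set $\widehat Y_{\reg} \cap \Omega$ is a bundle of punctured discs over the connected manifold $Y_{\reg}(\cplx)$, so it is connected. This contradicts Theorem \ref{thm:vanishing}.
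\end{proof}

\subsection{Changing the field}
\label{ss:fields}
\begin{lem}
\label{lem:transfer}
Let $Z$ be a closed subvariety of $\A^n_{\Q}$ or $\PP^n_{\Q}$. If $Z$ is a set-theoretic complete intersection over some formally real field, then it is one over $\real$.
\end{lem}

\begin{proof}
Let $g_1,\ldots,g_s$ be generators of the ideal of $Z$ with rational coefficients. By assumption, \eqref{eq:certificate} has a polynomial solution over some real closed field. Fix $N$ and the degrees of the polynomials in this solution, and in the projective case require the $f_i$ to be homogeneous. Then \eqref{eq:certificate} becomes a finite system of polynomial equations over $\Q$ in the coefficients of the $f_i$, $a_{ij}$ and $b_{ji}$. By the Tarski--Seidenberg principle \cite[Chapter 5]{BCR}, a system of this kind that is solvable in one real closed field is solvable in $\real$.
\end{proof}

\section{Curves in projective three-space}
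\label{s:curves}
We now take $r = 2$ and compute $\lambda$ for space curves. Subsection \ref{ss:congruence} determines it modulo $4$ in terms of the degree and the genus, which gives Theorem \ref{thmintro:curves}. Subsection \ref{ss:quadric} determines it up to sign for curves on the anisotropic quadric.

\subsection{A congruence modulo four}
\label{ss:congruence}
\begin{prop}
\label{prop:congruence}
Let $C \subset \PP^3_{\real}$ be a smooth geometrically connected curve of degree $d$ and genus $g$ with no real points. Then
\[
\lambda(C) \equiv (d-1)(d-2) - 2g \pmod 4.
\]
\end{prop}

\begin{proof}
Projection from a general point of $\PP^3$ maps $C_{\cplx}$ birationally onto a plane curve whose only singularities are ordinary nodes \cite[Chapter IV, \S 3]{Har77}. Real points are Zariski dense in $\PP^3$, so we may take the center to be $[v]$ with $v \in \real^4$. The number of nodes is
\[
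h = \tfrac12 (d-1)(d-2) - g.
\]
Thus $[v]$ lies on no tangent line of $C$ and on exactly $h$ secant lines. Each of these secants meets $C$ in exactly two points, and the tangent lines at the two points are skew.

Complex conjugation permutes the $h$ secants. So the number $h_{\real}$ of real ones satisfies $h_{\real} \equiv h \pmod 2$. Since $C$ has no real points, each real secant meets $C$ in a pair $\{p,\bar p\}$ of conjugate points.

We use $v$ to evaluate \eqref{eq:lambda}. Suppose $z \in \widehat C$ and $\im z = v$. Then $v$ is a linear combination of $z$ and $\bar z$, so the real line joining the distinct points $[z]$ and $[\bar z]$ is one of our secants. Conversely, suppose a real secant through $[v]$ meets $C$ at $p = [\zeta]$ and $\bar p$. The map $c \mapsto \im(c\zeta)$ is an isomorphism from $\cplx$ onto the real plane spanned by $\re \zeta$ and $\im \zeta$, and this plane contains $v$. So there is exactly one point $z \in \widehat C$ over $p$ with $\im z = v$. The corresponding point over $\bar p$ is $-\bar z$.

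The tangent space $T = T_z\widehat C$ is the complex plane lying over the tangent line to $C$ at $p$. The tangent lines at $p$ and $\bar p$ are skew, so $T \cap \overline T = 0$. In particular $T$ contains no nonzero real vector, and $\im: T \to \real^4$ is an isomorphism. Hence $v$ is a regular value.

Finally, the involution $z \mapsto -\bar z$ preserves $\widehat C$ and does not change imaginary parts. It is antiholomorphic and $\widehat C$ has complex dimension $2$, so it preserves the orientation of $\widehat C$. Therefore $\varepsilon(-\bar z) = \varepsilon(z)$. Each real secant thus contributes $\pm 2$ to the sum, and $\lambda(C) \equiv 2h_{\real} \equiv 2h \pmod 4$.
\end{proof}

\begin{thm}
\label{thm:curves}
Let $C \subset \PP^3_{\real}$ be a smooth geometrically connected curve of degree $d$ and genus $g$ with no real points. If $d \equiv 2g \pmod 4$, then $C$ is not a set-theoretic complete intersection over $\real$. The cone over $C$ is not defined set-theoretically by two real formal power series at its vertex.
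\end{thm}

\begin{proof}
A general real plane meets $C$ in pairs of conjugate points, so $d$ is even. Hence $(d-1)(d-2) \equiv d-2 \pmod 4$, and Proposition \ref{prop:congruence} gives
\[
\lambda(C) \equiv d - 2 - 2g \equiv 2 \pmod 4.
\]
Now apply Corollary \ref{cor:obst}(2).
\end{proof}

\begin{cor}
\label{cor:everycurve}
Let $C$ be a smooth projective geometrically connected real curve of genus $g$ with no real points. For every $d \geq 2g+4$ with $d \equiv 2g \pmod 4$, there is an embedding $C \hookrightarrow \PP^3_{\real}$ of degree $d$ whose image is not a set-theoretic complete intersection over $\real$.
\end{cor}

\begin{proof}
Every closed point of $C$ has degree $2$, so $C$ has a divisor of degree $d$. This divisor is very ample and embeds $C$ in $\PP^{d-g}_{\real}$. A general real projection to $\PP^3$ is still an embedding, and Theorem \ref{thm:curves} applies to its image.
\end{proof}

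\subsection{Curves on the anisotropic quadric}
\label{ss:quadric}
Let $Q \subset \PP^3_{\Q}$ be the quadric $x_0^2+x_1^2+x_2^2+x_3^2 = 0$. It has no real points, and $Q_{\cplx} \cong \PP^1 \times \PP^1$.

\begin{prop}
\label{prop:bidegree}
If $C \subset Q_{\cplx}$ is a reduced curve of bidegree $(a,b)$, then $\lambda(C) = \pm(a-b)$. Consequently, a geometrically integral real curve on $Q$ is a set-theoretic complete intersection over $\real$ if and only if it is the complete intersection of $Q$ with another real surface.
\end{prop}

\begin{proof}
Let $\pi: P \to Q(\cplx)$ be the circle bundle formed by the unit vectors of $\widehat Q$, and let $\phi: P \to S^3$ be the map $z \mapsto \im z/|\im z|$. By homogeneity, $\lambda(C)$ is the degree of $\phi$ on the $3$-cycle $\pi^{-1}(C)$. The class of this cycle is the image of $[C]$ under the Gysin homomorphism $H_2(Q(\cplx)) \to H_3(P)$. So $\lambda(C)$ is a linear function of $(a,b)$.

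If $L \subset Q_{\cplx}$ is a line, then $\im: \widehat L \to \real^4$ is a linear isomorphism, so $\lambda(L) = \pm 1$. The reflection $x_0 \mapsto -x_0$ exchanges the two rulings of $Q$. It is holomorphic, commutes with $\im$, and reverses the orientation of $\real^4$. So lines in opposite rulings have opposite values of $\lambda$, which proves the formula.

Now let $C$ be real and geometrically integral. If $a \neq b$, Corollary \ref{cor:obst}(2) applies. If $a = b$, then the sections of $\mathcal O_Q(a)$ vanishing on $C$ form a one-dimensional space defined over $\real$, so $C$ is cut out on $Q$ by a real form of degree $a$.
\end{proof}

\begin{ex}
\label{ex:macaulay}
Let $C \subset \PP^3_{\Q}$ be the image of the conic $x^2+y^2+z^2 = 0$ under
\[
[x_0:x_1:x_2:x_3] = [x^2-y^2:2xy:xz:yz].
\]
Over $\Q(i)$ the conic is parametrized by $x+iy = s^2$, $x-iy = -t^2$, $z = st$. In terms of this parametrization,
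\begin{equation}
\label{eq:macaulay}
(x_0+ix_1,\ \ x_2+ix_3,\ \ -x_2+ix_3,\ \ x_0-ix_1) = (s^4,\ s^3t,\ st^3,\ t^4).
\end{equation}
So $C$ is a smooth quartic of genus $0$, and over $\Q(i)$ it is Macaulay's quartic. On $C$ we have $x_0^2+x_1^2 = z^4$ and $x_2^2+x_3^2 = -z^4$. Hence $C$ lies on $Q$ and has no real points. By Theorem \ref{thm:curves} and Lemma \ref{lem:transfer}, it is not a set-theoretic complete intersection over any formally real field. This completes the proof of Theorem \ref{thmintro:curves}.

Proposition \ref{prop:bidegree} gives a second proof, since $C$ has bidegree $(1,3)$ and so $\lambda(C) = \pm 2$. Three equations over $\Q$ do suffice: one may take the equation of $Q$ together with the real and imaginary parts of
\[
(x_2+ix_3)^3 + (x_0+ix_1)^2(x_2-ix_3).
\]
\end{ex}

\begin{rem}
The example places a restriction on equations for Macaulay's quartic in its usual coordinates $(y_0,y_1,y_2,y_3) = (s^4,s^3t,st^3,t^4)$. Under \eqref{eq:macaulay}, conjugation of the $x_j$ becomes
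\[
\tau(y_0,y_1,y_2,y_3) = (\bar y_3,-\bar y_2,-\bar y_1,\bar y_0).
\]
If two complex forms $f,g$ define the quartic set-theoretically, then the ideal $(f,g)$ cannot be stable under $\tau$. Otherwise it would descend to a homogeneous ideal of $\real[x_0,\ldots,x_3]$ with two generators. In particular, if $f$ and $g$ have real coefficients in the $y_j$, then $(f,g)$ is not stable under the linear involution $(y_0,y_1,y_2,y_3) \mapsto (y_3,-y_2,-y_1,y_0)$ of the curve.
\end{rem}

\section{Surfaces in affine four-space}
\label{s:surfaces}
This section applies Theorem \ref{thm:euler} to surfaces. Subsection \ref{ss:criterion} proves the criterion of Theorem \ref{thmintro:criterion}, and Subsection \ref{ss:veronese} gives the counterexample to Murthy's question.

\subsection{The normal Euler number}
\label{ss:criterion}
\begin{prop}
\label{prop:necessary}
Let $Z \subset \A^4_{\real}$ be a smooth surface that is a set-theoretic complete intersection over $\real$. Then every compact component $M$ of $Z(\real)$ has normal Euler number zero. In particular, $\chi(M)$ is even.
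\end{prop}

\begin{proof}
By Theorem \ref{thm:euler}, the restriction of $e(\nu)$ to $M$ is a torsion element of $H^2(M,\Z(\nu)) \cong \Z$. For the last statement, recall Whitney's congruence: the normal Euler number of a closed connected surface $M$ smoothly embedded in $\real^4$ is congruent to $2\chi(M)$ modulo $4$ \cite{Whitney,Massey}.
\end{proof}

For the converse we use the doubling construction of Ferrand and Szpiro \cite{Ferrand,Szpiro}, as Murthy did in \cite{Mur78}. We include the argument for completeness.

\begin{lem}
\label{lem:ferrand}
Let $k$ be a field and $Z \subset \A^4_k$ a smooth surface with normal bundle $N$. If $N \otimes \omega_Z$ has a nowhere vanishing section, then $Z$ is a set-theoretic complete intersection over $k$.
\end{lem}

\begin{proof}
Let $A$ be the polynomial ring, let $I$ be the ideal of $Z$, and write $\omega = \omega_Z \cong \det N$. The section is a surjection $I/I^2 \to \omega$. Let $J$ be the kernel of the composite $I \to \omega$. Locally along $Z$ there are generators $u,v$ of $I$ with $J = (u,v^2)$. So $J$ is a local complete intersection with radical $I$.

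There is an exact sequence of projective $A/I$-modules
\[
0 \longrightarrow I^2/IJ \longrightarrow J/IJ \longrightarrow J/I^2 \longrightarrow 0.
\]
Here $I^2/IJ \cong (I/J)^{\otimes 2} \cong \omega^{2}$, while $J/I^2$ is the kernel of $I/I^2 \to \omega$ and so is isomorphic to $\omega^{-2}$. Thus $\det(J/J^2)$ is trivial modulo the nilpotent ideal $I/J$, and hence is trivial.

It follows that $\Ext^1_A(J,A) \cong \det(J/J^2)^{-1}$ is cyclic. By Serre's construction, a generator defines an extension $0 \to A \to P \to J \to 0$ with $P$ projective of rank $2$. By the Quillen--Suslin theorem $P$ is free, so $J$ is generated by two elements.
\end{proof}

We also need two splitting theorems. Let $E$ be a vector bundle of rank $2$ on a smooth geometrically connected affine surface $Z$ over $k$.
\begin{itemize}[noitemsep,topsep=1pt]
\item[(a)] If $k = \cplx$, then $E$ has a nowhere vanishing section if and only if $c_2(E) = 0$ in $CH^2(Z)$ \cite{MS,Mur94}.
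\item[(b)] If $k = \real$, then $E$ has a nowhere vanishing section if and only if $c_2(E) = 0$ in $CH^2(Z)$ and the real vector bundle $E(\real)$ on $Z(\real)$ has zero Euler class with twisted coefficients.
\end{itemize}
Statement (b) rests on the work of Bhatwadekar, Das and Mandal \cite{BDM} and is given in this form in \cite{AFL}; see also \cite{Lerbet} for vector bundles on real affine surfaces. We use (b) only for the ``if'' direction of the next theorem.

\begin{thm}
\label{thm:criterion}
Let $Z \subset \A^4_{\real}$ be a smooth geometrically connected surface such that $c_1(\omega_Z)^2$ vanishes in $CH^2(Z_{\cplx})$. Then $Z$ is a set-theoretic complete intersection over $\cplx$. It is one over $\real$ if and only if every compact component of $Z(\real)$ has normal Euler number zero.
\end{thm}

\begin{proof}
Since $CH^2(\A^4) = 0$, the self-intersection formula gives $c_2(N) = 0$. As $\omega_Z \cong \det N$, we obtain
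\[
c_2(N \otimes \omega_Z) = 2\,c_1(\omega_Z)^2.
\]
This class vanishes over $\cplx$ by hypothesis. So (a) and Lemma \ref{lem:ferrand} give the first statement, which is Murthy's. The class also vanishes in $CH^2(Z)$, because it is the pushforward of $c_1(\omega_Z)^2$ along the double cover $Z_{\cplx} \to Z$.

The condition on normal Euler numbers is necessary by Proposition \ref{prop:necessary}. Assume that it holds. The real bundle attached to $N \otimes \omega_Z$ is $\nu \otimes \det \nu$. Since $\nu$ has rank $2$ and admits a metric, this bundle is isomorphic to $\nu$. The Euler class of $\nu$ vanishes on the compact components by assumption. It vanishes on the noncompact components because they have no cohomology in degree $2$. Now apply (b) and Lemma \ref{lem:ferrand}.
\end{proof}

A smooth rational complex affine surface has $CH^2 = 0$, so the hypothesis holds when $Z$ is geometrically rational. This proves Theorem \ref{thmintro:criterion}.

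\subsection{The affine Veronese surface}
\label{ss:veronese}
\begin{thm}
\label{thm:veronese}
Let $q = x^2+y^2+z^2$. The morphism
\[
\PP^2_{\Q} \setminus \{q = 0\} \longrightarrow \A^4_{\Q}, \qquad [x:y:z] \longmapsto q^{-1}\cdot(x^2-y^2,\ 2xy,\ xz,\ yz)
\]
is a closed immersion. Its image $Z$ is not a set-theoretic complete intersection over any formally real field, but it is one over $\cplx$.
\end{thm}

\begin{proof}
View the Veronese surface in $\PP^5$ as the locus of symmetric $3 \times 3$ matrices of rank one. Its secant and tangent lines consist of matrices of rank at most $2$. So projection from the matrix $\operatorname{diag}(1,1,-2)$, which has rank $3$, embeds it in $\PP^4$. The linear forms vanishing at this matrix correspond to the quadratic forms spanned by $q$, $x^2-y^2$, $2xy$, $xz$ and $yz$. Removing the hyperplane that corresponds to $q$ gives the asserted closed immersion.

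The conic $q = 0$ has no real points, so $Z(\real) \cong \real\PP^2$. This is a closed surface of Euler characteristic $1$. By Proposition \ref{prop:necessary} and Lemma \ref{lem:transfer}, $Z$ is not a set-theoretic complete intersection over any formally real field. Since $Z$ is rational, the last assertion follows from Theorem \ref{thm:criterion}.
\end{proof}

\begin{rem}
A local complete intersection of dimension at most one, or of codimension one, in affine space is a set-theoretic complete intersection over any field. So Question \ref{q:murthy} has no counterexample of smaller dimension or codimension. The example also shows that the minimal number of equations defining a smooth variety can drop under a finite extension of the ground field.
\end{rem}

\section{Clutching functions and determinantal examples}
\label{s:clutching}
In this section we prove Theorem \ref{thmintro:determinantal}. Subsection \ref{ss:linking} identifies the invariant $\lambda$ of a determinantal variety with a homotopy class in a complex Stiefel manifold. Subsection \ref{ss:clifford} makes this class nonzero by using the clutching function of a real vector bundle on $S^{2r}$.

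\subsection{Linking with the determinantal locus}
\label{ss:linking}
Fix integers $r \geq 2$ and $N \geq 2r$, and put $a = N-r+1$. Let $\mathcal M$ be the space of complex $N \times a$ matrices, and let $D \subset \mathcal M$ be the locus of matrices of rank less than $a$. Then $D$ is irreducible of codimension $r$. Its singular locus $D'$ consists of the matrices of rank less than $a-1$, and has codimension $2r+2$.

The complement $\mathcal M \setminus D$ deformation retracts onto the Stiefel manifold $U(N)/U(r-1)$, which is $(2r-2)$-connected and has $\pi_{2r-1} \cong \Z$. For a map $\phi: S^{2r-1} \to \mathcal M \setminus D$, let $\lk(\phi)$ be the intersection number with $D$ of any extension of $\phi$ to the ball. This defines a homomorphism
\[
\lk: \pi_{2r-1}(\mathcal M \setminus D) \longrightarrow \Z.
\]
It takes the value $1$ on the boundary of a small complex disc transverse to $D$, so it is an isomorphism.

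\begin{lem}
\label{lem:linking}
Let $F = F_0 + F_1: \cplx^{2r} \to \mathcal M$, where $F_0$ is constant and $F_1$ is linear. Assume that $F_1(x) \notin D$ for all nonzero $x \in \real^{2r}$. Assume also that, at all points outside $\real^{2r}$, the map $F$ avoids $D'$ and is transverse to $D$, and that $Z := F^{-1}(D)$ has pure dimension $r$. Then $Z \cap \real^{2r}$ is compact, and
\[
\lambda(Z) = \pm \lk(F_1|_{S^{2r-1}}).
\]
\end{lem}

\begin{proof}
The set $D$ is a closed cone. So there is an $R > 0$ such that
\begin{equation}
\label{eq:far}
F_1(x) + t\,(F_0 + iF_1(v)) \notin D
\end{equation}
whenever $x,v \in \real^{2r}$, $|x| \geq R$, $|v| \leq 1$ and $0 \leq t \leq 1$. In particular $Z \cap \real^{2r}$ lies in the open ball $B_R \subset \real^{2r}$ of radius $R$.

Evaluate \eqref{eq:lambda} with $W = B_R + iB_1$ and a small nonzero regular value $v$. Up to a sign depending only on $r$, the sum is the intersection number of $Z$ with the ball $B_R + iv$. At the intersection points $F$ is holomorphic and transverse to $D$, so it preserves the orientations of the normal spaces. Hence this number is the intersection number of $F|_{B_R+iv}$ with $D$, which is $\lk(F|_{\partial B_R + iv})$. By \eqref{eq:far}, the map $F|_{\partial B_R + iv}$ is homotopic to $F_1|_{\partial B_R}$ in $\mathcal M \setminus D$.
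\end{proof}

\subsection{Perturbing the Clifford matrices}
\label{ss:clifford}
\begin{lem}
\label{lem:clifford}
Let $r \geq 2$ be even. For some $N \geq 2r$ there is a linear map $F_1: \cplx^{2r} \to \mathcal M$ with real coefficients such that $F_1(x) \notin D$ for all nonzero real $x$, and $\lk(F_1|_{S^{2r-1}}) \neq 0$.
\end{lem}

\begin{proof}
Since $4$ divides $2r$, we have $\widetilde{KO}(S^{2r}) \cong \Z$. By \cite[Theorem 11.5]{ABS}, a generator is clutched by Clifford multiplication on an irreducible graded module over the real Clifford algebra of $\real^{2r}$. In other words, there is a linear map $\sigma$ from $\real^{2r}$ to the real $N \times N$ matrices, for some $N$, which sends $S^{2r-1}$ into $O(N)$ and represents a generator of $\pi_{2r-1}(O)$. For a fixed nonzero vector $s$, the map $x \mapsto \sigma(x)s$ is injective, so $N \geq 2r$.

Complexification $\widetilde{KO}(S^{2r}) \to \widetilde K(S^{2r})$ is injective, because its composite with realification is multiplication by $2$. So $\sigma|_{S^{2r-1}}$ has infinite order in $\pi_{2r-1}(U(N))$. Consider the exact sequence
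\[
\pi_{2r-1}(U(r-1)) \longrightarrow \pi_{2r-1}(U(N)) \longrightarrow \pi_{2r-1}(U(N)/U(r-1)).
\]
The group on the left is finite, since the rational homotopy of $U(r-1)$ lies in degrees at most $2r-3$. Therefore $\sigma$ has nonzero image on the right. That image is represented by the first $a$ columns of $\sigma$, and we take these columns as $F_1$.
\end{proof}

\begin{thm}
\label{thm:determinantal}
Let $r \geq 2$ be even. There is a smooth, geometrically connected, arithmetically Cohen--Macaulay subvariety $Y \subset \PP^{2r}_{\Q}$ of codimension $r$, whose hyperplane section at infinity $Y_\infty \subset \PP^{2r-1}_{\Q}$ has the same properties, such that the following holds. None of the varieties
\[
Y_\infty \subset \PP^{2r-1}, \qquad (Y \setminus Y_\infty) \times \A^{j} \subset \A^{2r+j} \quad (j \geq 0)
\]
is a set-theoretic complete intersection over any formally real field.
\end{thm}

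\begin{proof}
Take $N$ as in Lemma \ref{lem:clifford}, and consider linear maps
\[
\widetilde F: \cplx \oplus \cplx^{2r} \longrightarrow \mathcal M, \qquad \widetilde F(x_0,x) = x_0F_0 + F_1(x).
\]
The cone $D'$ has codimension $2r+2$. By Bertini's theorem, there is therefore a nonempty Zariski open set of pairs $(F_0,F_1)$ for which, away from the origin, both $\widetilde F$ and $F_1$ avoid $D'$ and are transverse to $D$. The two conclusions of Lemma \ref{lem:clifford} are open conditions on a real map $F_1$ in the Euclidean topology. So we can choose a pair $(F_0,F_1)$ with rational coefficients that satisfies all these conditions.

Let $Y \subset \PP^{2r}$ and $Y_\infty \subset \PP^{2r-1}$ be defined by the maximal minors of $\widetilde F$ and $F_1$ respectively. They are smooth of codimension $r$. They are arithmetically Cohen--Macaulay by \cite{EN}, and since they have positive dimension they are geometrically connected. The choice of $F_1$ ensures that $Y_\infty$ has no real points.

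The affine variety $Z = Y \setminus Y_\infty$ is $(F_0+F_1)^{-1}(D)$, and $\widehat Y_\infty = F_1^{-1}(D)$. Lemma \ref{lem:linking} applies to both, and shows that $\lambda(Z)$ and $\lambda(Y_\infty)$ are equal to $\pm\lk(F_1|_{S^{2r-1}}) \neq 0$. By Corollary \ref{cor:obst} and Lemma \ref{lem:transfer}, neither $Z$ nor $Y_\infty$ is a set-theoretic complete intersection over any formally real field. Finally, $r$ equations for $Z \times \A^j$ would restrict to $r$ equations for $Z$ on the slice $\A^{2r} \times 0$.
\end{proof}

\begin{ex}
For $r = 2$ we may take $N = 4$ and let $\sigma$ be quaternion multiplication. Then $Y_\infty$ is a determinantal sextic curve of genus $3$, so it is also covered by Theorem \ref{thm:curves}. By Corollary \ref{cor:obst}(2), its ideal gives a prime of height $2$ in $\real[[x_1,x_2,x_3,x_4]]$ that has a Cohen--Macaulay quotient, stays prime over $\cplx$, and is not the radical of an ideal with two generators.
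\end{ex}

\begin{rem}
The Euler class of a real vector bundle of odd rank is killed by $2$, and that of a bundle of rank greater than the dimension of the base is zero. So Theorem \ref{thm:euler} can obstruct a smooth subvariety of codimension $r$ in $\A^n$ only if $r$ is even and $n \geq 2r$. Theorem \ref{thm:determinantal} gives a counterexample to Question \ref{q:murthy} for every such pair $(n,r)$.
\end{rem}

\begin{question}
Let $C \subset \PP^3_{\real}$ be a smooth geometrically connected curve that either has a real point or satisfies $\lambda(C) = 0$. If $C$ is a set-theoretic complete intersection over $\cplx$, must it be one over $\real$?
\end{question}

\end{document}
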